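\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{titlesec}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\KK}{\mathrm{K3}}

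\title{\textbf{The topology of real hyper-K\"ahler fourfolds\\ of $\KK^{[2]}$-type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\emph{We describe the real loci of all hyper-K\"ahler fourfolds of $\KK^{[2]}$-type, or equivalently the fixed loci of their antisymplectic involutions. Outside two sporadic cases, which come from cubic fourfolds, every such involution is obtained from an involution of a K3 surface by passing to the Hilbert square and applying deformations, flops and hyper-K\"ahler rotation. We deduce a formula for the number of connected components, and the sharp bound $56$ for it. One part of the classification extends to all dimensions.}
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the topology of real structures on compact hyper-K\"ahler manifolds. We show how to read off the real locus of a fourfold of $\KK^{[2]}$-type from the action of complex conjugation on its second cohomology.

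\subsection{The topology of real hyper-K\"ahler manifolds.}
The real loci of K3 surfaces were classified by Kharlamov and Nikulin \cite{Kha,Nik79}. The next case is that of manifolds of \emph{$\KK^{[n]}$-type}, the K\"ahler deformations of the Hilbert scheme $S^{[n]}$ of a K3 surface $S$. Hyper-K\"ahler rotation turns a real structure into a holomorphic antisymplectic involution and conversely, so the problem is to describe the fixed loci of such involutions.

For $n=2$, Beauville \cite{Bea11} computed the total Chern numbers of the fixed surface. The possible invariant lattices were listed by Boissi\`ere, Camere and Sarti \cite{BCS}, the deformation types were described by Joumaah \cite{Jou}, and geometric models were constructed in \cite{OW,CKKM}. Billi, Fu, Grossi and Kharlamov \cite{BFGK} proved that the Smith--Thom bound is never attained. These results do not give the components of the fixed locus in general, or even their number. This number is known in special families, notably for involutions induced by a K3 surface \cite{Bea11,Bai,KR}, and, by a theorem of Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS}, when the invariant lattice is generated by a class of square $2$. Here we treat every involution in dimension four.

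\subsection{Hilbert schemes with involution.}
By a \emph{pair} $(X,\iota)$ we mean a manifold $X$ of $\KK^{[n]}$-type, $n\geq2$, together with a holomorphic involution $\iota$ that changes the sign of the symplectic form. Its fixed locus $F$ is a Lagrangian submanifold. We write $\Lambda=H^2(X,\ZZ)$ for the Beauville--Bogomolov lattice, $T$ and $N$ for its invariant and anti-invariant parts, and $r$ for the rank of $T$. A K3 surface gives rise to pairs in two different ways.

\begin{example}\label{ex:hol}
Let $j$ be a holomorphic antisymplectic involution of a K3 surface $S$, with fixed curves $C_1,\dots,C_k$. We have $H^2(S^{[2]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta$, where $2\delta$ is the class of the divisor of non-reduced subschemes. The induced involution $j^{[2]}$ acts as $j^*\oplus 1$. The components of its fixed locus are $S/j$, the surfaces $\Sym^2C_i$, and the products $C_i\times C_{i'}$ with $i<i'$.
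\end{example}

\begin{example}\label{ex:real}
Let $c$ be a real structure on a K3 surface $S$, with $S(\RR)=\Sigma_1\sqcup\dots\sqcup\Sigma_k$. The induced real structure $c^{[n]}$ acts on $H^2(S,\ZZ)\oplus\ZZ\delta$ as $c^*\oplus(-1)$, and rotation turns $(S^{[n]},c^{[n]})$ into a pair. A real point of $S^{[2]}$ consists of two real points, two conjugate points, or a real tangent direction. Thus
\begin{equation}\label{eq:realhilb}
S^{[2]}(\RR)=F_0\ \sqcup\ \bigsqcup_{i<i'}\Sigma_i\times\Sigma_{i'},
\end{equation}
where $F_0$ is connected. It is obtained by gluing $(S\setminus S(\RR))/c$ to the spaces of unordered pairs of distinct points of the $\Sigma_i$ along the circle bundles $\PP(T\Sigma_i)$; compare \cite{KR}.
\end{example}

On the surface $S$, rotation exchanges the two kinds of involution. On the Hilbert square it does not, because the signs on $\delta$ differ. We will see that Example \ref{ex:real} accounts for nearly all the involutions that Example \ref{ex:hol} misses.

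\subsection{Classification of the fixed loci.}
Let $n=2$. Call a class $\delta\in\Lambda$ \emph{exceptional} if $\delta^2=-2$ and $(\delta,\Lambda)=2\ZZ$. Call two pairs \emph{related} if they have deformations that are equivariantly birational. The fixed components of related pairs correspond to each other, and agree up to deformation and birational equivalence (Lemma \ref{lem:flop}).

\begin{theorem}\label{thm:main}
Let $(X,\iota)$ be a pair of dimension four. Exactly one of the following holds.
\begin{itemize}
\item[$(\mathrm R)$] The lattice $N$ contains an exceptional class. Then $(X,\iota)$ is equivariantly diffeomorphic to $(S^{[2]},c^{[2]})$ for a real K3 surface $(S,c)$, and $F$ is given by \eqref{eq:realhilb}. If $g$ is the largest genus of a component of $S(\RR)$, with $g=0$ when $S(\RR)=\emptyset$, then the complex surface $F_0$ has
\[
q=0,\qquad p_g=g(g-1)/2,\qquad K^2=4g(g-1).
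\]
\item[$(\mathrm H)$] The lattice $T$ contains an exceptional class. Then $(X,\iota)$ is related to a pair $(S^{[2]},j^{[2]})$ as in Example \ref{ex:hol}.
\item[$(\mathrm S_7)$] No exceptional class is an eigenvector, and $r=7$. Then $F$ has two components. Up to deformation and birational equivalence, they are a cubic surface and the Fano surface of a smooth cubic threefold.
\item[$(\mathrm S_{14})$] No exceptional class is an eigenvector, and $r=14$. Then $F$ has seven components. It is diffeomorphic to the disjoint union of three $S^2$-bundles over $S^2$ and of $S^{[2]}(\RR)$, where $S$ is a K3 surface whose real locus consists of three spheres.
\end{itemize}
All four cases occur.
\end{theorem}

For instance, the covering involution of a smooth double EPW sextic \cite{OG} has $T=\langle2\rangle$ and is of type $(\mathrm R)$. Its fixed surface is therefore diffeomorphic to the real locus of the Hilbert square of a K3 surface whose real locus is connected of genus $10$.

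\subsection{The number of connected components.}
Theorem \ref{thm:main} has the following consequence, which contains the analogue of Harnack's bound for these fourfolds.

\begin{theorem}\label{thm:count}
Let $X$ be of $\KK^{[2]}$-type, and let $\sigma$ be a real structure or a holomorphic antisymplectic involution on $X$. Put
\[
m=\left\lceil \tfrac12\dim_{\FF_2}\frac{H^2(X,\ZZ)^{\sigma}}{(1+\sigma^*)H^2(X,\ZZ)}\right\rceil .
\]
Then the fixed locus of $\sigma$ has exactly $1+m(m+1)/2$ connected components, with one exception: if $\sigma^*$ is conjugate to $j^*\oplus1$ for a fixed-point-free involution $j$ as in Example \ref{ex:hol}, then $m=1$ and the fixed locus is connected. The possible numbers of components are
\[
1,\ 2,\ 4,\ 7,\ 11,\ 16,\ 22,\ 29,\ 37,\ 46,\ 56,
\]
and all of them occur.
\end{theorem}

\subsection{Variant in higher dimension.}
For $n\geq3$ we do not obtain a complete classification. We do obtain the counterpart of type $(\mathrm R)$ for most lattices. Consider the condition
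\begin{equation}\tag{$*$}\label{eq:star}
(x,\Lambda)=\ZZ\quad\text{for every primitive }x\in T .
\end{equation}
Equivalently, $\Lambda^\vee\cap T_\QQ=T$, or again the projection $\Lambda\to T^\vee$, $x\mapsto(x+\iota^*x)/2$, is onto. It implies that $T^\vee/T\cong(\ZZ/2)^a$ for some $a$.

\begin{theorem}\label{thm:higher}
Let $(X,\iota)$ be a pair of dimension $2n$ that satisfies \eqref{eq:star}, with $r+a\leq20$. Then $(X,\iota)$ is equivariantly diffeomorphic to $(S^{[n]},c^{[n]})$ for a real K3 surface $(S,c)$ with invariant lattice $T$. The number of components of $F$ is
\[
\sum_{0\leq i\leq n,\ i\equiv n\ (2)}\binom ki,
\]
where $k=0$ if $T\cong U(2)\oplus E_8(2)$, and $k=1+(r-a)/2$ otherwise.
\end{theorem}

For $T=\langle2\rangle$, this recovers the connectedness proved in \cite{FMOS} for classes of divisibility one.

\subsection{Organization of the paper.}
Section \ref{sec:def} compares pairs that have the same action on cohomology. Section \ref{sec:hilb} studies real Hilbert schemes and proves Theorem \ref{thm:higher}. In Section \ref{sec:lattice} we find exceptional eigenvectors in all but two cases. These two cases are realized in Section \ref{sec:cubic}, where Theorems \ref{thm:main} and \ref{thm:count} are proved.

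\subsection{Notation and conventions.}
A real structure is an anti-holomorphic involution. Root lattices are negative definite, $U$ is the hyperbolic plane, $\Lambda_{\KK}=U^3\oplus E_8^2$ and $\widetilde\Lambda=\Lambda_{\KK}\oplus U$. For an even lattice $L$ of signature $(l_+,l_-)$, we put $\sgn L=l_+-l_-$, and $A_L=L^\vee/L$ carries its quadratic form with values in $\QQ/2\ZZ$. The lattice is \emph{$2$-elementary} if $A_L\cong(\ZZ/2)^{a_L}$. We then set $\varepsilon_L=0$ if $x^2\in\ZZ$ for all $x\in L^\vee$, and $\varepsilon_L=1$ otherwise. For a pair, $T$ has signature $(1,r-1)$ and $N$ has signature $(2,21-r)$. The topological Euler characteristic is denoted by $e$.

\section{Deformations and flops of pairs}\label{sec:def}

In this section we show that the action on $\Lambda$ determines a pair up to deformation, complex conjugation and birational equivalence. We first recall the results that we use, and then follow the fixed locus through a flop.

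\subsection{Rotation.}\label{sec:rot}
Let $\sigma$ be a real structure on an irreducible hyper-K\"ahler manifold $(X,I)$. The Ricci-flat metric in an anti-invariant K\"ahler class is $\sigma$-invariant. After multiplying the holomorphic symplectic form $\Omega=\omega_J+i\omega_K$ by a constant of modulus one, we have $\sigma^*\Omega=\overline\Omega$. Then $\sigma$ acts on $(\omega_I,\omega_J,\omega_K)$ with signs $(-,+,-)$, so it is holomorphic and antisymplectic for $J$. The construction can be reversed. It changes neither the underlying smooth involution nor the deformation type of the manifold.

\subsection{Torelli theorems.}
Let $X$ be of $\KK^{[n]}$-type. The following facts are due to Huybrechts \cite{Huy}, Verbitsky \cite{Ver} and Markman, unless indicated otherwise; see \cite[Sections 1, 5 and 9]{Mar}.
\begin{itemize}
\item[(T1)] There is a primitive embedding $\Lambda\subset\widetilde\Lambda$, canonical up to $O(\widetilde\Lambda)$ and constant in families. Its orthogonal complement is $\ZZ v$ with $v^2=2n-2$. For $S^{[n]}$ it is the embedding in $H^2(S,\ZZ)\oplus U$ with $v\in U$. An isometry between the lattices of two such manifolds is a parallel transport operator if and only if it extends to $\widetilde\Lambda$ and preserves the natural orientation of positive three-spaces. For $n=2$, every isometry extends.
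\item[(T2)] A primitive class $\rho\in\Lambda$ of negative square is a \emph{wall class} if the saturation of $\ZZ v+\ZZ\rho$ in $\widetilde\Lambda$ contains some $w\neq0$ with $w^2\geq-2$ and $0\leq(w,v)\leq v^2/2$. The hyperplanes orthogonal to the wall classes of type $(1,1)$ cut the positive cone into chambers, one of which is the K\"ahler cone \cite{BM,BHT,Mon}. In each component of the moduli space of marked manifolds, every period occurs, with every chamber as K\"ahler cone.
\item[(T3)] If there is a parallel transport Hodge isometry between two such manifolds, they are bimeromorphic. If it takes a K\"ahler class to a K\"ahler class, it is induced by an isomorphism. An automorphism acting trivially on $\Lambda$ is the identity \cite{Bea83,HT}.
\end{itemize}
For a pair $(X,\iota)$, remove from $\{x\in T_\RR: x^2>0\}$ the hyperplanes orthogonal to the wall classes that lie in $T$. Let $\mathcal K(X,\iota)$ be the connected component that contains the invariant K\"ahler classes.

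\begin{theorem}[{Joumaah \cite[Section 9]{Jou}}]\label{thm:jou}
Two pairs are deformation equivalent if and only if some parallel transport operator intertwines the involutions and identifies their cones $\mathcal K$.
\end{theorem}

\subsection{Pairs with the same action on cohomology.}
We apply this criterion in two forms.

\begin{proposition}\label{prop:compare}
Let $(X_1,\iota_1)$ and $(X_2,\iota_2)$ be pairs. Let $\varphi\colon\Lambda_1\to\Lambda_2$ be an isometry that intertwines the involutions and extends to $\widetilde\Lambda$.
\begin{enumerate}
\item If \eqref{eq:star} holds, then the two pairs are equivariantly diffeomorphic.
\item If $n=2$, then $(X_1,\iota_1)$ is related to $(X_2,\iota_2)$ or to its complex conjugate.
\end{enumerate}
\end{proposition}

\begin{proof}
After replacing $\varphi$ by $-\varphi$ if necessary, it preserves orientations, so it is a parallel transport operator by (T1). Replacing $X_2$ by its complex conjugate changes the sign of the K\"ahler cone, but not the orientation or the embedding in $\widetilde\Lambda$, since both manifolds lie in one twistor family. We may therefore assume that $\varphi(\mathcal K(X_1,\iota_1))$ and $\mathcal K(X_2,\iota_2)$ lie in the same half of the cone $\{x^2>0\}\subset T_{2,\RR}$.

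(1) The sublattice $T\oplus\ZZ v\subset\widetilde\Lambda$ is primitive. Indeed, if $x+\lambda v\in\widetilde\Lambda$ with $x\in T_\QQ$ and $\lambda\in\QQ$, then $x\in\Lambda^\vee\cap T_\QQ=T$, and hence $\lambda\in\ZZ$. Let $\rho\in T$ be a wall class, and let $w$ be as in (T2). Then $w\in\ZZ v\oplus\ZZ\rho$, so $(w,v)$ is a multiple of $v^2$ and must vanish. This forces $w=\pm\rho$ and $\rho^2=-2$.

The reflections in the $(-2)$-classes of $T$ are monodromy operators that commute with the involution. They generate a group that acts transitively on the chambers in each half of the cone. By Theorem \ref{thm:jou} the pairs are deformation equivalent, hence equivariantly diffeomorphic.

(2) The period domain in $\PP(N_{1,\CC})$ has two components. In the one containing the period of $X_1$, choose $p_1$ with $p_1^\perp\cap\Lambda_1=T_1$, and put $p_2=\varphi(p_1)$. By our normalization, $p_2$ lies in the component containing the period of $X_2$.

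By (T2) there is a manifold $X_i'$, identified by parallel transport with $X_i$, whose period is $p_i$ and whose K\"ahler cone contains $\mathcal K(X_i,\iota_i)$. It is projective, with $\NS(X_i')=T_i$. By (T3), $\iota_i^*$ is induced by an involution $\iota_i'$ of $X'_i$. By Theorem \ref{thm:jou}, $(X_i',\iota_i')$ is a deformation of $(X_i,\iota_i)$. Finally, (T3) gives a birational map $f\colon X_1'\dashrightarrow X_2'$. Both involutions act by $1$ on the N\'eron--Severi lattice and by $-1$ on its complement. So $f^{-1}\iota_2'f\iota_1'$ acts trivially on $\Lambda_1$. It fixes an ample class, so it is regular, and it is the identity by (T3).
\end{proof}

\begin{lemma}\label{lem:flop}
Let $(X_1,\iota_1)$ and $(X_2,\iota_2)$ be pairs of dimension four with isometric actions on cohomology. After possibly conjugating $X_2$, there is a bijection between their fixed components under which corresponding surfaces have birational deformations.
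\end{lemma}

\begin{proof}
The fixed loci in a family of pairs form a smooth proper family. We may thus replace $X_i$ by the manifold $X_i'$ of the previous proof. The map $f$ is a composition of flops between projective varieties \cite{Kaw}. By \cite[Theorem 1.1]{WW}, each of them is the Mukai flop along a disjoint union of Lagrangian planes. The involution acts trivially on the N\'eron--Severi lattice of every intermediate model. It is therefore regular on that model and preserves the flopped locus.

It remains to treat one such flop. A fixed component that is not a flopped plane meets the open set on which the flop is an isomorphism. So these components correspond birationally on the two sides. If a flopped plane is a fixed component, the involution acts by $-1$ on its normal bundle. It then acts trivially on the exceptional divisor of the blow-up, and hence on the dual plane. The converse holds by symmetry.
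\end{proof}

\section{Real Hilbert schemes}\label{sec:hilb}

The purpose of this section is to compute the invariants of Example \ref{ex:real}, and to deduce Theorem \ref{thm:higher}.

\subsection{Involutions of K3 surfaces and numerical invariants.}
By Section \ref{sec:rot}, the next theorem applies equally to holomorphic antisymplectic involutions and to real structures.

\begin{theorem}[Nikulin \cite{Nik79,Nik83}]\label{thm:nik}
Every involution of $\Lambda_{\KK}$ whose invariant lattice $L$ has signature $(1,l-1)$ is induced by an antisymplectic involution of a K3 surface. The lattice $L$ is $2$-elementary. The fixed locus is empty if $(l,a_L,\varepsilon_L)=(10,10,0)$, that is, if $L\cong U(2)\oplus E_8(2)$. Otherwise it has $k=1+(l-a_L)/2$ components. These are two tori if $(l,a_L,\varepsilon_L)=(10,8,0)$. In all remaining cases they are a surface of genus $(22-l-a_L)/2$ and $k-1$ spheres. The values taken by $k$ are $1,\dots,10$.
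\end{theorem}

For a pair of dimension four, Beauville \cite{Bea11} proved that
\begin{equation}\label{eq:beauville}
e(F)=\frac{(2r-21)^2+23}{2},\qquad K_F^2=(2r-21)^2-1 .
\end{equation}
In particular, the signatures of the components of $F$ add up to $(K_F^2-2e(F))/3=-8$.

\subsection{The real locus of a Hilbert scheme.}
Let $(S,c)$ be a real K3 surface, and let $\Sigma_1,\dots,\Sigma_k$ be the components of $S(\RR)$, of genera $g_1,\dots,g_k$.

\begin{lemma}\label{lem:components}
The components of $S^{[n]}(\RR)$ correspond to the subsets $J\subset\{1,\dots,k\}$ with $|J|\leq n$ and $|J|\equiv n \pmod 2$.
\end{lemma}

\begin{proof}
To a real subscheme, attach the set $J$ of indices $i$ for which its length along $\Sigma_i$ is odd. This set is locally constant, since points leave $S(\RR)$ in conjugate pairs. The subsets that occur are those in the statement. Reduced subschemes are dense in the manifold $S^{[n]}(\RR)$, and those with a prescribed number of points on each $\Sigma_i$ form a connected set. Two points on the same $\Sigma_i$ can be exchanged for a conjugate pair by passing through a real tangent direction. Hence subschemes with the same $J$ lie in the same component.
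\end{proof}

\begin{lemma}\label{lem:F0}
The component $F_0$ in \eqref{eq:realhilb} satisfies $H^1(F_0,\QQ)=0$ and $e(F_0)=12+2\sum_i g_i(g_i-1)$.
\end{lemma}

\begin{proof}
Put $e_i=2-2g_i$. The decomposition in Example \ref{ex:real} gives
\[
e(F_0)=\frac{24-\sum_i e_i}{2}+\sum_i\frac{e_i^2-e_i}{2}=12+2\sum_i g_i(g_i-1).
\]
The Hilbert--Chow morphism maps $F_0$ onto the space $\overline F_0$ obtained by gluing each $\Sym^2\Sigma_i$ to $S/c$ along the diagonal $\Sigma_i$. Its non-trivial fibres are the circles $\PP(T_x\Sigma_i)$. We have $H^1(S/c,\QQ)=0$, and the diagonal $\Sigma_i\to\Sym^2\Sigma_i$ induces isomorphisms on rational $H^0$ and $H^1$. So $H^1(\overline F_0,\QQ)=0$ by Mayer--Vietoris.

By the Leray spectral sequence, it now suffices to show that each circle $\PP(T_x\Sigma_i)$ is torsion in $H_1(F_0,\ZZ)$. Twice its class is the image of a meridian of the diagonal in $\Sigma_i\times\Sigma_i$. This meridian bounds in the complement of the diagonal, because $\{x\}\times\Sigma_i$ meets the diagonal transversally in one point.
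\end{proof}

\subsection{Pairs of arbitrary dimension.}
We can now prove the result in higher dimension.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
We use \cite[Theorem 1.14.4]{Nik79}: an even lattice $M$ of signature $(m_+,m_-)$ has a primitive embedding, unique up to isometry, in an even unimodular lattice of signature $(l_+,l_-)$ if $l_\pm>m_\pm$ and the corank exceeds the minimal number of generators of $A_M$ by at least two.

There is no even unimodular lattice of signature $(1,19)$, so $r\leq19$. As $22-r\geq a+2$, the lattice $T$ embeds primitively in $\Lambda_{\KK}$. Being $2$-elementary, it is the invariant lattice of an involution of $\Lambda_{\KK}$. Theorem \ref{thm:nik} provides a real K3 surface $(S,c)$ with invariant lattice $T$. The invariant lattice of $c^{[n]}$ is then $T$ as well.

The manifolds $X$ and $S^{[n]}$ give two embeddings of $T\oplus\ZZ v$ in $\widetilde\Lambda$. Both are primitive, as we saw in the proof of Proposition \ref{prop:compare}(1). Their corank is $23-r\geq(a+1)+2$, so they differ by an isometry of $\widetilde\Lambda$. Its restriction to $v^\perp$ identifies the invariant lattices, and therefore intertwines the involutions. The theorem follows from Proposition \ref{prop:compare}(1), Theorem \ref{thm:nik} and Lemma \ref{lem:components}.
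\end{proof}

\section{Exceptional eigenvectors}\label{sec:lattice}

From now on $n=2$, so that $\Lambda\cong\Lambda_{\KK}\oplus\langle-2\rangle$. The lattices $T$ and $N$ were classified in \cite{BCS}. In this section we determine when an involution preserves such a splitting of $\Lambda$.

\subsection{Two-elementary lattices.}
We recall \cite[Theorems 3.6.2 and 3.6.3]{Nik79}. The discriminant form of an even $2$-elementary lattice $L$ is determined by $a_L$, $\varepsilon_L$ and $\sgn L$ modulo $8$. If $L$ is indefinite, it is determined by its signature, $a_L$ and $\varepsilon_L$, and $O(L)\to O(A_L)$ is onto. Given $l_+,l_-,a\geq0$ and $\varepsilon\in\{0,1\}$, put $l=l_++l_-$ and $s=l_+-l_-$. A lattice with these invariants exists if and only if:
\begin{itemize}
\item[(N1)] $a\leq l$ and $a\equiv l\pmod2$;
\item[(N2)] $\varepsilon=0$ implies $s\equiv0\pmod4$; $a=0$ implies $\varepsilon=0$ and $s\equiv0\pmod8$; $a=1$ implies $s\equiv\pm1\pmod8$; and $a=2$, $s\equiv4\pmod8$ imply $\varepsilon=0$;
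\item[(N3)] $\varepsilon=0$ and $a=l$ imply $s\equiv0\pmod8$.
\end{itemize}

Let $(X,\iota)$ be a pair. An element of $T^\vee$ or $N^\vee$ has the form $(y\pm\iota^*y)/2$ with $y\in\Lambda^\vee$, and $y\pm\iota^*y\in\Lambda$ because $A_\Lambda\cong\ZZ/2$. So $T$ and $N$ are $2$-elementary. The group $\Gamma=\Lambda/(T\oplus N)$ injects into $A_T$ and into $A_N$, and $|A_T|\,|A_N|=2|\Gamma|^2$. We may therefore name the two lattices $\{T,N\}=\{P,Q\}$ so that $\Gamma\cong A_P$. Then
\begin{equation}\label{eq:glue}
A_Q=A_P(-1)\oplus\langle u\rangle,\qquad u^2=-\tfrac12\in\QQ/2\ZZ ,
\end{equation}
where the first summand is the image of $\Gamma$, and $u$ represents the generator of $A_\Lambda$. Note that $P=T$ if and only if \eqref{eq:star} holds. Since $\Lambda$ projects onto $P^\vee$, we also have
\begin{equation}\label{eq:parity}
\varepsilon_P=0\quad\Longleftrightarrow\quad(x,\iota^*x)\text{ is even for all }x\in\Lambda .
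\end{equation}

\subsection{The two sporadic involutions.}
If $\delta$ is exceptional, then $\Lambda=\delta^\perp\oplus\ZZ\delta$ and $\delta^\perp\cong\Lambda_{\KK}$. Comparing discriminants shows that an exceptional eigenvector can only lie in $Q$.

\begin{proposition}\label{prop:lattice}
The lattice $Q$ contains an exceptional class except in the following two cases, where it contains none:
\begin{itemize}
\item[$(\mathrm S_7)$] $P=N$, $r=7$, $a_N=6$ and $\varepsilon_N=0$;
\item[$(\mathrm S_{14})$] $P=T$, $r=14$, $a_T=8$ and $\varepsilon_T=0$.
\end{itemize}
In each of these cases, $\iota^*$ is unique up to conjugation in $O(\Lambda)$.
\end{proposition}

\begin{proof}
Let $(q_+,q_-)$ be the signature of $Q$, so $q_+\in\{1,2\}$. If $q_-=0$, then $Q$ is $\langle2\rangle$ or $\langle2\rangle^2$. Neither discriminant form takes the value $-1/2$, contrary to \eqref{eq:glue}. Thus $Q$ is indefinite.

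We claim that $Q$ contains an exceptional class if and only if there is an even lattice $Q'$ of signature $(q_+,q_--1)$ with discriminant form $A_P(-1)$. Given $\delta$, take $Q'=Q\cap\delta^\perp$. Conversely, given $Q'$, we have $Q\cong Q'\oplus\ZZ\delta$ with $\delta^2=-2$. Since $O(Q)\to O(A_Q)$ is onto, we can choose this isomorphism so that $\delta/2$ represents $u$. Then $\delta/2\in\Lambda^\vee$, and $\delta$ is exceptional.

The lattice $Q'$ would have rank $22-\rk P$, invariants $a_P$ and $\varepsilon_P$, and $\sgn Q'=-16-\sgn P$. These numbers satisfy (N1) because $Q$ does, and (N2) because $P$ does. So $Q'$ fails to exist exactly when
\[
\varepsilon_P=0,\qquad a_P=22-\rk P,\qquad \sgn P\equiv4\pmod 8 .
\]
Here $\rk P\geq11$, as $a_P\leq\rk P$. If $P=T$, then $\sgn P=2-r$ and $r\leq21$, so $r=14$. If $P=N$, then $\sgn P=4-\rk N$ and $\rk N\leq22$, so $\rk N=16$ and $r=7$.

In both cases $P$ and $Q$ are indefinite with known invariants, hence unique. The overlattice $\Lambda$ of $P\oplus Q$ is determined by an embedding $A_P(-1)\to A_Q$ as in \eqref{eq:glue}. Two such embeddings differ by an element of $O(A_Q)$, which lifts to $O(Q)$.
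\end{proof}

\begin{corollary}\label{cor:RH}
The assertions of Theorem \ref{thm:main} hold for pairs of types $(\mathrm R)$ and $(\mathrm H)$.
\end{corollary}

\begin{proof}
Let $\delta$ be an exceptional eigenvector. By Theorem \ref{thm:nik}, the restriction of $\iota^*$ to $\delta^\perp$ is induced both by a holomorphic antisymplectic involution and by a real structure of a K3 surface. If $\delta\in T$, compare $(X,\iota)$ with Example \ref{ex:hol} by Proposition \ref{prop:compare}(2); the complex conjugate of such an example is again one. If $\delta\in N$, then \eqref{eq:star} holds, and we compare with Example \ref{ex:real} by Proposition \ref{prop:compare}(1).

In the latter case at most one $\Sigma_i$ has genus larger than one. By Lemma \ref{lem:F0}, $q(F_0)=0$ and $e(F_0)=12+2g(g-1)$. The products $\Sigma_i\times\Sigma_{i'}$ have signature zero, so $F_0$ has signature $-8$. Hence $K_{F_0}^2=2e(F_0)-24=4g(g-1)$ and $1+p_g(F_0)=(e(F_0)-8)/4=1+g(g-1)/2$.
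\end{proof}

\section{Lines on cubic fourfolds}\label{sec:cubic}

In this section we realize the two sporadic involutions and finish the proofs. For a smooth cubic fourfold $Y$, the variety of lines $\mathcal F(Y)$ is of $\KK^{[2]}$-type. The incidence correspondence gives an isomorphism $\alpha\colon H^4(Y,\ZZ)\to H^2(\mathcal F(Y),\ZZ)$. It sends the square of the hyperplane class to the Pl\"ucker class, of square $6$, and restricts to an anti-isometry between their orthogonal complements \cite{BD}. If $Y$ is real, then $\alpha$ anticommutes with complex conjugation.

\subsection{Smoothing a real nodal cubic.}
The relation between nodal cubic fourfolds and sextic K3 surfaces is classical, see \cite{Has}. Finashin and Kharlamov \cite{FK} used it to classify real cubic fourfolds, and the lattice of $(\mathrm S_{14})$ is that of their irregular class. Krasnov \cite{Kra} compared the real lines on certain cubic fourfolds with real Hilbert squares. We give a direct argument for the case that we need.

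\begin{construction}\label{cons}
Put $\mathsf q=x_1^2+x_2^2+x_3^2+x_4^2-x_5^2$. Let $f$ be a small real perturbation of the cubic form $x_4(4x_4^2-x_5^2)$ such that $S=\{\mathsf q=f=0\}\subset\PP^4$ is smooth. Then $S$ is a real K3 surface, and $S(\RR)$ consists of three spheres. Denote its hyperplane class by $h$ and its real structure by $c$. Define
\[
Y_t=\{x_0\,\mathsf q+f+t\,x_0^3=0\}\subset\PP^5 .
\]
The only singular point of $Y_0$ is the ordinary double point $o=(1:0:\dots:0)$. Projection from $o$ identifies the blow-up of $Y_0$ at $o$ with the blow-up of $\PP^4$ along $S$. Fix a small $\eta>0$, and put $Y_\pm=Y_{\pm\eta}$ and $X_\pm=\mathcal F(Y_\pm)$. These are smooth real varieties.
\end{construction}

\begin{lemma}\label{lem:lines}
We have $X_+(\RR)\cong S^{[2]}(\RR)$, and $X_-(\RR)$ is diffeomorphic to the disjoint union of $S^{[2]}(\RR)$ and an $S^2$-bundle over $S(\RR)$.
\end{lemma}

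\begin{proof}
Let $\mathcal F=\{(\ell,t):\ell\subset Y_t\}$. We study the proper function $t$ on $\mathcal F(\RR)$ along its zero set.

At a line $\ell\subset Y_0$ that avoids $o$, the morphism $t$ is smooth, because $\ell$ lies in the smooth locus of $Y_0$ \cite{AK}. Such a line is the graph $x_0=-\mu$ of a linear form $\mu$ on a line $L\subset\PP^4$ with $f|_L=\mu\,\mathsf q|_L$. If $L$ is not contained in the quadric, then $L\cap\{\mathsf q=0\}$ is a subscheme of $S$ of length two. Conversely, such a subscheme determines $L$ and $\mu$, provided its span is not contained in the quadric. The quadric contains no real line. So the real lines of $Y_0$ that avoid $o$ form a compact manifold diffeomorphic to $S^{[2]}(\RR)$.

The lines through $o$ are parametrized by $S$. In the chart $x_0=1$, write a nearby line as $\{z+\lambda b:\lambda\in\CC\}$, normalized by $b_i=1$ and $z_i=0$ for a suitable index $i$. The equations of $\mathcal F$ are
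\[
f(b)=0,\quad \mathsf q(b)+df_b(z)=0,\quad d\mathsf q_b(z)+df_z(b)=0,\quad t=-\mathsf q(z)-f(z).
\]
At a point with $z=0$ and $b\in S$, the first three have independent differentials, since $S$ is smooth and $\mathsf q$ is non-degenerate.Thus $\mathcal F$ is smooth along $S=\{z=0\}$, with normal space $b^\perp/b$, where the orthogonal is taken for $\mathsf q$. The function $t$ vanishes to second order along $S$, with quadratic part $-\mathsf q$. For real $b$, the form $\mathsf q$ is positive definite on the three-dimensional space $b^\perp/b$. Hence $t$ has a non-degenerate local maximum along $S(\RR)$. The lemma follows from the Morse--Bott lemma and Ehresmann's theorem.
\end{proof}

Let $\sigma_\pm$ be the real structure of $X_\pm$, and $r_\pm$ the rank of its invariant lattice.

\begin{lemma}\label{lem:even}
We have $|r_+-r_-|=1$. For one of the two signs, $(x,\sigma_\pm^*x)$ is even for all $x\in H^2(X_\pm,\ZZ)$.
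\end{lemma}

\begin{proof}
The proof has three steps.

\textbf{Step 1:} \emph{For $s\in H^2(S,\ZZ)$, we have $s\cdot c^*s\equiv s\cdot h\pmod2$.} The projection $\pi=(x_1:x_2:x_3)\colon S\to\PP^2$ is finite of degree six. For the unperturbed form $f$, the fibre over each real point consists of six distinct real points, and this persists under a small perturbation. So $\pi$ is unramified over $\RR\PP^2$, and $\pi^{-1}(\RR\PP^2)=S(\RR)$. Modulo $2$, the class of $\RR\PP^2$ is that of a line. Hence $[S(\RR)]\equiv h$. We conclude by Arnold's congruence $s\cdot c^*s\equiv s\cdot[S(\RR)]$, see \cite{DK}.

\textbf{Step 2:} \emph{Let $c_\pm$ be complex conjugation on $H^4(Y_\pm,\ZZ)$, and let $\nu$ be the vanishing class. If $y$ lies in the primitive cohomology and $y\cdot\nu=0$, then $y\cdot c_\pm y$ is even.} As $y\cdot\nu=0$, the class $y$ is represented by a cycle outside a Milnor ball. The complement of this ball embeds equivariantly in the blow-up $\widetilde Y$ of $\PP^4$ along $S$, away from the strict transform of the quadric.

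Let $H$ be the hyperplane class of $\PP^4$, and $E$ the exceptional divisor of $\widetilde Y$. The blow-up formula reads
\[
H^4(\widetilde Y,\ZZ)=\ZZ H^2\oplus\beta(H^2(S,\ZZ)),\qquad \beta(s)\cdot\beta(s')=-s\cdot s',
\]
and $\beta$ commutes with conjugation up to sign. Away from the quadric, $H$ agrees with the hyperplane class of $\PP^5$. So our cycle is orthogonal to $H^2$, and its class is $\beta(s)$ for some $s$. It misses the quadric, whose class is $2H-E$. Therefore $0=\beta(s)\cdot(2H-E)\cdot H=\pm s\cdot h$. By Step 1, the number $y\cdot c_\pm y=\pm s\cdot c^*s$ is even.

\textbf{Step 3:} \emph{Conclusion.} Identify the cohomology of $Y_+$ and $Y_-$ along a half-circle in the $t$-plane. The product $c_+c_-$ is the monodromy, which is the reflection $y\mapsto y-(y\cdot\nu)\nu$, where $\nu^2=2$. Moreover $c_\pm\nu\in\{\nu,-\nu\}$. This gives $|r_+-r_-|=1$, as well as
\[
y\cdot c_+y\equiv y\cdot c_-y+y\cdot\nu\pmod 2 .
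\]
Both functions $y\mapsto y\cdot c_\pm y$ are additive modulo $2$. Let $V$ be the primitive cohomology. Together with the square of the hyperplane class, it spans a sublattice of index $3$ in the unimodular lattice $H^4(Y_\pm,\ZZ)$. Hence $V=(V\cap\nu^\perp)\oplus\ZZ y_0$ as a group, with $y_0\cdot\nu$ odd. By Step 2, both functions vanish on the first summand. One of them also vanishes on $y_0$, and thus on $V$.

For that sign, $(x,\sigma_\pm^*x)$ is even on $\alpha(V)$ and on the Pl\"ucker class. These span a subgroup of index $3$, so it is even for all $x$.
\end{proof}

\begin{proposition}\label{prop:S14}
The pair obtained by rotating $(X_-,\sigma_-)$ is of type $(\mathrm S_{14})$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:F0} and \ref{lem:lines}, $X_+(\RR)$ has four components and Euler characteristic $24$, while $X_-(\RR)$ has seven components and Euler characteristic $36$. Both have vanishing first rational Betti number. By \eqref{eq:beauville}, $r_+\in\{8,13\}$ and $r_-\in\{7,14\}$.

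Suppose that $r_+=8$. By Proposition \ref{prop:lattice} and Corollary \ref{cor:RH}, $X_+$ is then of type $(\mathrm R)$ or $(\mathrm H)$, for a K3 involution with invariant lattice of rank $8$ or $7$. By Theorem \ref{thm:nik}, that involution fixes a surface of genus at least $3$. As $X_+(\RR)$ is disconnected, Example \ref{ex:real}, or Example \ref{ex:hol} with Lemma \ref{lem:flop}, gives a component with positive first Betti number. This is a contradiction. Thus $r_+=13$, and $r_-=14$ by Lemma \ref{lem:even}.

By \eqref{eq:parity} and (N2), the sign given by Lemma \ref{lem:even} has $\varepsilon_P=0$ and $\sgn P\equiv0\pmod4$. Now $(\sgn T,\sgn N)$ equals $(-11,-6)$ for $r=13$, and $(-12,-5)$ for $r=14$. So the sign is minus, and $X_-$ has $P=T$ and $\varepsilon_T=0$. If it were of type $(\mathrm R)$, then $7=1+\binom k2$ would give $k=4$, and hence $a_T=8$ by Theorem \ref{thm:nik}. These are the invariants of $(\mathrm S_{14})$, which is not of type $(\mathrm R)$. By Proposition \ref{prop:lattice}, the only remaining possibility is $(\mathrm S_{14})$.
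\end{proof}

\subsection{Cubics with an Eckardt point.}
The second sporadic involution is one of Beauville's examples \cite{Bea11}. Let $Y=\{x_0^2x_1+G(x_1,\dots,x_5)=0\}$, with $G$ a general cubic form. Let $\iota$ be the involution of $\mathcal F(Y)$ induced by $x_0\mapsto-x_0$. An invariant line either lies in $\{x_0=0\}$ or passes through $(1:0:\dots:0)$. So the fixed locus consists of the Fano surface $\Phi$ of the threefold $\{G=0\}$ and of the cubic surface $\{x_1=G=0\}$. These surfaces are not symplectic, so $\iota$ is antisymplectic.

\begin{proposition}\label{prop:S7}
The pair $(\mathcal F(Y),\iota)$ is of type $(\mathrm S_7)$.
\end{proposition}

\begin{proof}
The surface $\Phi$ has ample canonical bundle, with $q=5$, $K^2=45$ and $e=27$, see \cite{CG}. Its signature is $-3$. In types $(\mathrm R)$ and $(\mathrm S_{14})$, every irregular fixed component has signature zero; for $(\mathrm S_{14})$ we use Propositions \ref{prop:compare}(1), \ref{prop:lattice} and \ref{prop:S14}.

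In type $(\mathrm H)$, a component of general type with $q=5$ can only correspond to $\Sym^2C$ with $C$ of genus $5$. This surface has $K^2=(5-1)(4\cdot5-9)=44$. It is minimal, because its only possible rational curve comes from a $g^1_2$ and has self-intersection $-4$. The value of $K^2$ on the minimal model of a surface of general type is invariant under deformation and birational equivalence. So type $(\mathrm H)$ is excluded by Lemma \ref{lem:flop}, and we conclude by Proposition \ref{prop:lattice}.
\end{proof}

\subsection{Proofs of the main theorems.}
It remains to assemble the results above.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:lattice}, the four cases are mutually exclusive and exhaustive. They occur by Examples \ref{ex:hol} and \ref{ex:real} and Propositions \ref{prop:S14} and \ref{prop:S7}. Types $(\mathrm R)$ and $(\mathrm H)$ were treated in Corollary \ref{cor:RH}. In each sporadic case, the action on $\Lambda$ is unique by Proposition \ref{prop:lattice}. For $(\mathrm S_7)$, apply Lemma \ref{lem:flop} to the pair of Proposition \ref{prop:S7}. For $(\mathrm S_{14})$, condition \eqref{eq:star} holds, so Proposition \ref{prop:compare}(1) gives an equivariant diffeomorphism with $(X_-,\sigma_-)$. The fixed locus is then given by Lemma \ref{lem:lines}.
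\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By rotation we may assume that $(X,\sigma)$ is a pair. The map $1+\sigma^*$ induces an isomorphism from $\Gamma$ onto $(1+\sigma^*)\Lambda/2T$. Hence $m=\lceil(r-a_P)/2\rceil$.

In type $(\mathrm R)$, the K3 involution has invariant lattice $T=P$. If its fixed locus is empty, then $m=0$ and $F=S/c$ is connected. Otherwise its fixed locus has $k=m+1$ components, and $F$ has $1+\binom k2=1+m(m+1)/2$ components.

In type $(\mathrm H)$, the invariant lattice $L$ of the K3 involution has rank $r-1$ and $a_L=a_P$. If the K3 involution has no fixed points, then $m=1$ and $F$ is connected; this is the stated exception. Otherwise $r-a_P=2k-1$, so $m=k$, and $F$ has $1+k+\binom k2=1+m(m+1)/2$ components.

In types $(\mathrm S_7)$ and $(\mathrm S_{14})$ we have $m=1$ and $m=3$, and $F$ has $2$ and $7$ components respectively. Finally, $k$ takes exactly the values $1,\dots,10$, so $m$ takes exactly the values $0,\dots,10$.
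\end{proof}

\end{document}
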